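\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\usepackage[text={6.3in,8.5in},centering,letterpaper]{geometry}

\def\cs{\mathbin{\#}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\U{\Upsilon}
\def\SU{\mathrm{SU}}
\def\SL{\mathrm{SL}}
\def\fg{\mathfrak g}
\def\ft{\mathfrak t}
\def\fn{\mathfrak n}
\def\call{\mathcal L}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\CS}{CS}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Independence of Torus Knots Modulo Alternating Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

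\begin{abstract}
Friedl, Livingston, and Zentner asked whether the nonalternating torus knots are linearly independent in the smooth concordance group modulo alternating knots. We show that they are, proving a conjecture of Aceto and Alfieri. If $T(3,4)$ and $T(3,5)$ are omitted, the result also holds in the topological category. The proof uses a secondary function attached to each jump in the signature function of a torus knot to build $\SL_2(\R)$ representations of concordance groups' exteriors.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{flz}, Friedl, Livingston, and Zentner asked whether the torus knots $T(p,q)$ with $3\le p<q$ are linearly independent in the quotient of the smooth concordance group by the subgroup generated by alternating knots. They proved this for the knots $T(p,p+1)$, using the Upsilon invariant of~\cite{oss}. Aceto and Alfieri~\cite{aceto-alfieri} conjectured that the answer is yes. They verified the conjecture for sums of positive torus knots, for linear combinations in which no braid index is repeated, and for all sums of two torus knots except $T(3,6n+2)\cs-T(3,6n+1)$. Their work, like that of Allen~\cite{allen}, calls on the secondary invariant $\U^2$ of Kim and Livingston~\cite{kim-livingston}.

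We will prove the conjecture: \emph{a sum of torus knots and their mirror images is smoothly concordant to an alternating knot only if, after cancelling mirror pairs, every summand is of the form $\pm T(2,n)$.} This is Theorem~\ref{thm:smooth}. Most of the argument applies to locally flat concordances, and Theorem~\ref{thm:top} shows that the torus knots other than $T(2,n)$, $T(3,4)$, and $T(3,5)$ are independent modulo alternating knots in the topological concordance group. We do not decide whether $T(3,4)$ and $T(3,5)$ can be included there, nor whether alternating can be replaced by quasi-alternating.

The invariant $\U^2$ itself cannot settle the question, since $T(3,3k+2)$ and $T(3,3k+1)\cs T(2,3)$ have stably equivalent knot Floer complexes~\cite{aceto-alfieri}. Our strategy has a parallel in~\cite{kim-livingston}. One works at a singular value of a parameter, where the minimizer of a filtration changes. The primary invariant records only a jump there, and jumps can cancel. The filtration levels between the competing minimizers carry secondary information with a definite sign, which survives in sums and lets one isolate an extremal summand. Here the signature function replaces $\U$, flat connections replace cycles, and the Chern--Simons function replaces the filtration. The outcome is Theorem~\ref{thm:reps}: a knot concordant to a sum of torus knots inherits a family of $\SL_2(\R)$ representations from an extremal summand. A convexity argument shows that alternating knots have too few such representations.

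Daemi and Scaduto~\cite{daemi-scaduto} and Imori~\cite{imori} used instanton homology to extend $\SU(2)$ representations of a single torus knot over smooth concordances. Section~\ref{sec:double} contains a formal power series version of the energy identity behind such results. The passage between $\SU(2)$ and $\SL_2(\R)$ at a root of the Alexander polynomial was studied by Frohman and Klassen~\cite{frohman-klassen} and by Dunfield and Rasmussen~\cite{dunfield-rasmussen}. The count of representations in~\cite{dunfield-rasmussen} already separates the torus knots of Theorem~\ref{thm:top} from alternating knots. Our task is to carry such a distinction across a concordance.

\section{Torus knot groups}\label{sec:groups}

We write elements of $\SL_2(\C)$ as
$$g=\begin{pmatrix} z & x\\ -x' & z'\end{pmatrix},\qquad zz'+xx'=1,$$
and let $D(\alpha)=\diag(e^{i\pi\alpha},e^{-i\pi\alpha})$. There are two commuting involutions of $\SL_2(\C)$: the map $\sigma(g)=(g^*)^{-1}$, and conjugation by $\diag(1,-1)$, which we denote $\iota$. The fixed set of $\sigma$ is $\SU(2)$, and that of $\iota\sigma$ is $\SU(1,1)\cong\SL_2(\R)$.

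Fix $\omega\in(0,1)$. For a space with first homology $\Z$, generated by a meridian $\mu$, let $\theta$ denote the diagonal representation with $\theta(\mu)=D(\omega)$. It makes $\fg=\mathfrak{su}(2)$ into a local system. This splits into its diagonal and off-diagonal parts, $\fg=\ft\oplus\fn$, where $\ft\cong\R$ is trivial and $\mu$ acts on $\fn\cong\C$ by $e^{2\pi i\omega}$.

By a \emph{deformation} we mean a homomorphism from the fundamental group to the points of $\SU(2)$ over $\R[[u]]$ or $\R[u]/u^k$ which equals $\theta$ modulo $u$ and sends $\mu$ to a diagonal matrix $D(\omega+\tau)$. For $f\in\R[[u]]$, we write $f\ge 0$ if $f$ is zero or its lowest nonzero coefficient is positive.

Now let $E$ be the exterior of $T(p,q)$ or of its mirror image, and choose integers with $pp'+qq'=1$. The standard presentation~\cite{burde-zieschang} can be rewritten as
$$\pi_1(E)=\langle a,b,h \ |\ h \text{ is central},\ a^p=h^{q'},\ b^q=h^{p'}\rangle .$$
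The element $\mu=ab$ is a meridian and $\lambda=h\mu^{-pq}$ is a longitude. The homology classes of $a$, $b$, and $h$ are $qq'$, $pp'$, and $pq$. Since $p'$ and $q'$ are relatively prime, $\mu$ and $a$ generate the group.

We call $\omega$ \emph{singular} for $T(p,q)$ if $e^{2\pi i\omega}$ is a root of the Alexander polynomial; that is, if $pq\omega$ is an integer but $p\omega$ and $q\omega$ are not. The roots are simple, so $H^1(E;\fn)\cong\C$ if $\omega$ is singular, and $H^1(E;\fn)=0$ otherwise.

\begin{proposition}\label{prop:rigid}
A deformation for $E$ is determined by $\tau$ and the off-diagonal entries of the image of $a$. If $\omega$ is not singular, it is determined by $\tau$ alone.
\end{proposition}

\begin{proof}
If two deformations with the same $\tau$ agree modulo $u^j$, their difference in order $j$ is a cocycle that vanishes on $\mu$. Its $\ft$--component is a homomorphism to $\R$, and so is zero. If the off-diagonal entries agree, its $\fn$--component vanishes on the generators $\mu$ and $a$. If $\omega$ is not singular, its $\fn$--component is the coboundary of a vector fixed by $\mu$, and again vanishes.
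\end{proof}

\subsection{Pivots}
The following description of the irreducible representations is well known; see~\cite{klassen}. Suppose that $\omega$ is singular, and let $\phi=\pi\omega qq'$ and $\psi=\pi\omega pp'$. These are multiples of $\pi/p$ and $\pi/q$, respectively, neither is a multiple of $\pi$, and $\phi+\psi=\pi\omega$. Any two matrices with traces $2\cos\phi$ and $2\cos\psi$ are conjugate to $\theta(a)$ and $\theta(b)$. Thus they define a representation that sends $h$ to $\theta(h)=\pm1$.

Require the product of the two matrices to be $D(\alpha)$. The trace conditions then say that the image of $a$ has diagonal entries $\cos\phi\pm iy$, where $y\sin\pi\alpha=\cos\psi-\cos\phi\cos\pi\alpha$. Its determinant is one precisely when $xx'=R(\alpha)$, where
\begin{equation}\label{eq:R}
R(\alpha)=\frac{\big(\cos\pi\alpha-\cos\pi\omega\big)\big(\cos(\phi-\psi)-\cos\pi\alpha\big)}{\sin^2\pi\alpha}.
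\end{equation}
We have $R(\omega)=0$ and $R'(\omega)=-2\pi\sin\phi\sin\psi/\sin\pi\omega\ne0$. Setting $x=x'=s$ and solving $R(\omega+\tau)=s^2$ for $\tau$ gives an analytic family of $\SU(2)$ representations $\rho_s$, defined for small real $s$. It satisfies
\begin{equation}\label{eq:family}
\rho_0=\theta,\qquad \tau=s^2/R'(\omega)+O(s^4),\qquad \rho_s(\lambda)=D(-pq\,\tau).
\end{equation}

We say that $T(p,q)$ is \emph{active} at $\omega$ if $\omega$ is singular and $R'(\omega)<0$. In other words, the family $\rho_s$ lies to the left of $\omega$.

\begin{definition}
If $T(p,q)$ is active at $\omega$, a \emph{pivot} is a deformation obtained from $\rho_s$ by substituting a series $s\in u\R[[u]]$. Otherwise, a pivot is a diagonal deformation over $\R[[u]]$ with $\tau\le0$.
\end{definition}

Note that $\tau\le0$ in both cases. The name is borrowed from~\cite{kim-livingston}; we will see that the pivots are the minimizers immediately to the left of $\omega$.

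\begin{proposition}\label{prop:active}
The least $\omega$ at which $T(p,q)$ is active is $\frac1p+\frac1q$. For this $\omega$, we have $R(\alpha)<0$ for all $\alpha\in(\omega,1)$.
\end{proposition}

\begin{proof}
Moving a multiple of $\pi$ from $\phi$ to $\psi$ does not change $R$, so we can assume $0<\phi<\pi$. Then $|\psi|<\pi$, and the knot is active if and only if $\psi>0$. In that case $\pi\omega=\phi+\psi\ge \pi/p+\pi/q$. The value $\omega=\frac1p+\frac1q$ is singular, and for it $\omega qq'=\frac1p+q'-p'$. Thus the normalized angles are $\phi=\pi/p$ and $\psi=\pi/q$, and the knot is active. Since $|\phi-\psi|<\pi\omega$, the last statement follows from~\eqref{eq:R}.
\end{proof}

\begin{example}
For $T(3,8)$ and $\omega=\frac{11}{24}$, the numerator of $R$ is
$$\big(\cos\pi\alpha-\cos\tfrac{11\pi}{24}\big)\big(\cos\tfrac{5\pi}{24}-\cos\pi\alpha\big).$$
The representations with $x=x'$ lie in $\SU(2)$ for $\frac5{24}<\alpha<\frac{11}{24}$ and in $\SU(1,1)$ for $\frac{11}{24}<\alpha<1$.
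\end{example}

\begin{example}\label{ex:30}
The value $\omega=\frac{11}{30}$ is singular for both $T(5,6)$ and $T(3,10)$. The first knot is active there and the second is not. The side on which $\rho_s$ lies determines the sign of the jump in the signature function~\cite{herald}, and the signature function of $T(5,6)\cs T(3,10)$ has no jump at $\omega$.
\end{example}

\section{Defining the secondary function, $\Phi$}\label{sec:phi}

A \emph{formal connection} is a power series $A$, without constant term, whose coefficients are $1$--forms with values in the flat bundle $\fg$. Its curvature is $F=dA+\frac12[A,A]$. Let $e\in\ft$ be the element for which $\tau e\,d\mu$ has holonomy $D(\omega+\tau)$ along $\mu$; here $d\mu$ is a closed form with period one on $\mu$. Scale the invariant inner product on $\fg$ so that $\langle e,e\rangle=1$. On a compact oriented three-manifold, set
$$\CS(A)=\int\big\langle A\wedge\big(\tfrac12dA+\tfrac16[A,A]\big)\big\rangle.$$
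In any dimension, the exterior derivative of the integrand is $\frac12\langle F\wedge F\rangle$.

We use two results of Goldman and Millson~\cite[Sections 2 and 6]{goldman-millson}. First, holonomy identifies flat formal connections, up to gauge, with formal deformations of $\theta$, up to conjugation. Second, a map of differential graded Lie algebras that is bijective on $H^0$ and $H^1$ and injective on $H^2$ induces an equivalence between their groupoids of flat elements.

Let $E$ be as in Section~\ref{sec:groups}, and let $d\mu$ and $d\lambda$ be the linear forms on $\partial E$ dual to $\mu$ and $\lambda$, with $d\mu$ extended over $E$. \emph{We orient $E$ by the condition $\int_{\partial E}d\mu\wedge d\lambda=1$.} Let $\call\subset\Omega^*(E;\fg)$ consist of the forms that, near $\partial E$, are constant multiples of $e$ in degree $0$, are of the form $(\tau\,d\mu+\ell\,d\lambda)e$ with $\tau$ and $\ell$ constant in degree $1$, and vanish in higher degrees. This is a differential graded Lie subalgebra.

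The inclusion of $\call$ is an isomorphism on $H^0$, $H^1$, and $H^2$. For the $\fn$--part, this holds because $H^*(\partial E;\fn)=0$. For the $\ft$--part, the groups are $\R$, $\R$, and $0$, because $H^1(\partial E;\R)\to H^2(E,\partial E;\R)$ is onto, with kernel generated by $d\mu$.

We now recall the Kuranishi construction~\cite{goldman-millson2}. Split each $\call^j$ as the sum of the coboundaries, a space $\mathcal H^j$ of cocycles representing cohomology, and a complement $\mathcal K^j$ to the cocycles. Choose the splittings to be invariant under the diagonal circle in $\SU(2)$, with $\mathcal H^1=\R e\,d\mu\oplus\C\xi$, and with the boundary coefficient of $d\mu$ vanishing on $\mathcal K^1$. There is a unique power series
$$A(\tau,w)=\tau e\,d\mu+w\xi+(\text{higher order terms in }\mathcal K^1),$$
in $\tau$ and the real and imaginary parts of $w$, whose curvature has no coboundary component. It is equivariant for the circle, which rotates $w$, and $A(\tau,0)=\tau e\,d\mu$. If $\omega$ is not singular, the variable $w$ is absent.

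Every flat element of $\call$ is gauge equivalent to one of the form $A(\tau,w)$. It follows that every deformation is the holonomy of a flat $A(\tau,w)$. (A conjugation relating the two commutes with the image of $\mu$, so it is diagonal and can be absorbed by rotating $w$.) We call $(\tau,w)$ \emph{coordinates} for the deformation. For diagonal deformations we take $w=0$.

\begin{definition}
Write $A(\tau,w)=(\tau\,d\mu+\ell\,d\lambda)e$ near $\partial E$. The \emph{secondary function} of $T(p,q)$ at $\omega$ is
$$\Phi=\CS(A(\tau,w))+\tfrac12\tau\ell .$$
\end{definition}

By equivariance, $\Phi$ and $\ell$ are power series in $\tau$ and $r=|w|^2$. Both vanish when $r=0$. We denote the partial derivatives of $\Phi(\tau,r)$ by subscripts.

\begin{theorem}\label{thm:phi}
Suppose that $\omega$ is singular. The curvature of $A(\tau,w)$ lies in the ideal generated by the real and imaginary parts of $w\Phi_r$, and $w\Phi_r=0$ whenever $A(\tau,w)$ is flat. There is a constant $c\ne0$, with the sign of $R'(\omega)$, such that
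$$\Phi(\tau,r)=\frac{pq}{2c^2}\,r\,\big(r-2c\tau+\text{terms of degree at least two in $\tau$ and $r$}\big).$$
\end{theorem}

\begin{proof}
By Stokes' theorem, the derivative of $\CS(A)$ in the direction $\dot A$ is $\int_E\langle\dot A\wedge F\rangle-\frac12(\tau\dot\ell-\ell\dot\tau)$. Hence, as in~\cite{kirk-klassen},
\begin{equation}\label{eq:variation}
\dot\Phi=\int_E\langle\dot A\wedge F\rangle+\ell\dot\tau .
\end{equation}

Write $F=F_{\mathcal H}+F_{\mathcal K}$. The Bianchi identity reads $dF_{\mathcal K}=-[A,F_{\mathcal H}+F_{\mathcal K}]$, and $d$ is injective on $\mathcal K^2$. Iterating, we find that $F_{\mathcal K}$ is a combination of the two real components of $F_{\mathcal H}$, with coefficients that vanish at the origin. By duality, the pairing between $\C\xi$ and $\mathcal H^2$ is nonsingular. Thus~\eqref{eq:variation} expresses the gradient of $\Phi$ in $w$, which is $2w\Phi_r$, as an invertible matrix applied to $F_{\mathcal H}$. This proves the first statement.

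Now write $\Phi=r(c_0+c_1\tau+c_2r+\cdots)$, and let $(\tau(s),w(s))$ be coordinates for $\rho_s$. The cocycle tangent to $\rho_s$ at $s=0$ vanishes on $\mu$ but not on $a$, so $w'(0)\ne0$. By~\eqref{eq:family}, $r=c\tau+O(s^3)$ along this family, where $c=|w'(0)|^2R'(\omega)$. The family is flat, so along it $\Phi_r=0$, and $\Phi_\tau=\ell=-pq\,\tau$ by~\eqref{eq:variation}. Comparing terms through order $s^2$ gives
$$c_0=0,\qquad c_1+2cc_2=0,\qquad cc_1=-pq.$$
The formula follows.
\end{proof}

The coefficient of $\tau r$ is the primary information: its sign is opposite for the two knots of Example~\ref{ex:30}. The coefficient of $r^2$ is positive for every torus knot. This has the following consequence.

\begin{corollary}\label{cor:gap}
Suppose that $\omega$ is singular, and let $(\tau,w_0)$ be coordinates for a pivot. For $w\in u\C[[u]]$, set $r=|w|^2$, $r_0=|w_0|^2$, and $G=\Phi(\tau,r)-\Phi(\tau,r_0)$. Then $G\ge0$. If $G\equiv0\bmod u^{2k}$, then $r\equiv r_0\bmod u^k$ and the curvature of $A(\tau,w)$ vanishes modulo $u^{k+1}$.
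\end{corollary}

\begin{proof}
If the knot is active, we use the coordinates of $\rho_s$ from the last proof, so that $\Phi_r(\tau,r_0)=0$. Then $G$ is the product of $(r-r_0)^2$ and a series with positive constant term, and $\Phi_r(\tau,r)$ is divisible by $r-r_0$. Since $u$ divides $w$, all the claims follow from Theorem~\ref{thm:phi}.

Otherwise $c>0$ and $r_0=0$, and we can assume $w\ne0$. Both $r$ and $-2c\tau$ are nonnegative, so their sum has order $j=\min\{\ord r,\ord\tau\}\ge1$. Hence $G\ge0$ and $\ord G=\ord r+j$. If this is at least $2k$, then $\ord r\ge k$ and
$$\ord(w\Phi_r)\ge\tfrac12\ord r+j>k. \qedhere$$
\end{proof}

\section{Doubled concordances}\label{sec:double}

Let $K$ be a connected sum of knots $\pm T_i$, where each $T_i$ is a nontrivial torus knot. Suppose that there is a locally flat concordance from $K$ to a knot $J$. It has a normal bundle~\cite[Section 9.3]{freedman-quinn}. Let $W$ be the double of its exterior along the exterior of $J$. Then $W$ has the homology of a circle, and it has an orientation-reversing reflection that preserves the class of $\mu$.

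The boundary $M=\partial W$ is the double of the exterior of $K$. It is built from a product $\Sigma\times S^1$, with $\Sigma$ a planar surface, by attaching two copies of the exterior of each $T_i$. The $S^1$ factor is the meridian and the components of $\partial\Sigma$ are the longitudes. The reflection interchanges the two copies, so the orientation of $M$ agrees with that of Section~\ref{sec:phi} on exactly one of them. We call this copy $E_i^+$ and the other $E_i^-$, and denote their longitudes by $\lambda_i^\pm$. Basepoints are joined by paths in $\Sigma$, so all the meridians are the same element $\mu\in\pi_1(W)$.

Let $I$ be the image of $H^2(W,M;\fg)\to H^2(W;\fg)$. It carries a nonsingular intersection form. Since $H^2(W;\ft)=0$, we have $I\subset H^2(W;\fn)$. Let $\beta_j=\dim_\R H^j(W;\fn)$, and let $n$ be the number of indices $i$ for which $\omega$ is singular for $T_i$.

\begin{proposition}\label{prop:dim}
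The maximal positive and negative definite subspaces of $I$ have real dimension $\beta_1-2n$.
\end{proposition}

\begin{proof}
Use coefficients in $\fn$. The product $\Sigma\times S^1$ and its boundary tori are acyclic, so $H^0(M)=0$ and $\dim_\R H^1(M)=4n$. In the exact sequence
$$0\to H^1(W,M)\to H^1(W)\to H^1(M)\to H^2(W,M)\to I\to0,$$
the relative groups have dimensions $\beta_3$ and $\beta_2$. Since $\chi(W)=0$ and $\beta_0=\beta_4=0$, we have $\beta_2=\beta_1+\beta_3$. Thus $\dim_\R I=2\beta_1-4n$. The reflection shows that the signature is zero.
\end{proof}

The manifold $W$ need not be smooth, but it is homotopy equivalent to a finite complex~\cite{west}, and hence to an open subset of a Euclidean space of large dimension. We can represent $M\to W$ by a smooth embedding in that open set. By forms on $W$ we mean forms on the open set, and $\int_W$ denotes integration over a smooth chain representing $[W,M]$. Stokes' theorem applies as usual.

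Let $\rho$ be a deformation for $W$ over $\R[u]/u^k$. It is the holonomy of a formal connection with curvature $F=u^kF_k+O(u^{k+1})$. By the Bianchi identity, $F_k$ is closed. Its class $o(\rho)\in H^2(W;\fg)$ is the usual obstruction to lifting $\rho$ to $\R[u]/u^{k+1}$.

This class can also be read from a cell structure with one vertex. Lift the images of the generators in any way. The relators then take values $1+u^k\kappa_k+O(u^{k+1})$, and the cellular $2$--cochain $\kappa_k$ is a cocycle representing $\pm o(\rho)$. Indeed, for the lifts given by holonomy, $\pm\kappa_k$ is obtained by integrating $F_k$ over the $2$--cells, and a change of lifts changes $\kappa_k$ by a coboundary.

\begin{theorem}\label{thm:energy}
Choose a pivot for each $E_i^+$, all with the same $\tau\in u\R[[u]]$. Let $\rho$ be a deformation for $W$ over $\R[u]/u^k$ that agrees with these pivots modulo $u^k$. Then
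\begin{enumerate}
\item $\rho(\lambda_i^-)=\rho(\lambda_i^+)$ for all $i$;
\item $o(\rho)\in I$ and $o(\rho)\cdot o(\rho)\le0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first build a formal connection $A$ on $M$. On $E_i^+$, use the flat connection $A(\tau,w_i^+)$ of the pivot. On $E_i^-$, use $A(\tau,w_i^-)$, where $w_i^-$ is any lift to $u\C[[u]]$ of a coordinate for the restriction of $\rho$. Let $\ell_i^\pm$ be the boundary coefficients of $d\lambda$, and set $L=\sum_i(\ell_i^+-\ell_i^-)$.

On $\Sigma\times S^1$ the deformation $\rho$ commutes with $\rho(\mu)$, so it is diagonal. The relation in $H_1(\Sigma)$ then gives $L\equiv0\bmod u^k$. Choose a $1$--form $\eta$ on $\Sigma$ that equals $\ell_i^\pm d\lambda$ near the corresponding boundary component and has $d\eta=L\nu$, where $\nu$ is a fixed $2$--form supported in the interior, with integral $\pm1$. Set $A=(\tau\,d\mu+\eta)e$ on $\Sigma\times S^1$.

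Modulo $u^k$, the connection $A$ is flat and has the same holonomy as $\rho|_M$. Formal gauge transformations and forms extend from $M$ to $W$. Thus $A$ extends to a formal connection on $W$ that is flat modulo $u^k$, with holonomy $\rho$.

The contribution of $\Sigma\times S^1$ to $\CS(A|_M)$ is
$$\tfrac12\tau\int_{\Sigma\times S^1} d\mu\wedge d\eta=-\tfrac12\tau\int_{\partial(\Sigma\times S^1)}d\mu\wedge\eta=\tfrac12\tau L.$$
These are exactly the boundary terms in the secondary functions $\Phi_i$ of the $T_i$. Therefore
\begin{equation}\label{eq:energy}
\tfrac12\int_W\langle F\wedge F\rangle=\CS(A|_M)=-\sum_iG_i,\qquad G_i=\Phi_i(\tau,|w_i^-|^2)-\Phi_i(\tau,|w_i^+|^2).
\end{equation}
If $\omega$ is not singular for $T_i$, then $G_i$, $\ell_i^\pm$, and the curvature on $E_i^\pm$ are all zero.

The left side of~\eqref{eq:energy} is divisible by $u^{2k}$. By Corollary~\ref{cor:gap}, every $G_i$ is nonnegative, so every $G_i$ is divisible by $u^{2k}$. The same corollary now gives $|w_i^-|^2\equiv|w_i^+|^2$, and hence $\ell_i^-\equiv\ell_i^+$, modulo $u^k$. This proves (1).

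The corollary also shows that $F_k$ vanishes on each $E_i^-$, as it does on each $E_i^+$. Thus $F_k|_M=L_k\nu e$, where $L_k$ is the coefficient of $u^k$ in $L$. The $\ft$--component of $F_k$ is exact, since $H^2(W;\R)=0$. Integrating it over the closed surface formed from $\Sigma$ and Seifert surfaces in the $E_i^\pm$ gives $L_k=0$. So $F_k$ vanishes on $M$, and $o(\rho)\in I$. Finally, $\frac12\,o(\rho)\cdot o(\rho)$ is the coefficient of $u^{2k}$ in~\eqref{eq:energy}, which is at most zero.
\end{proof}

\section{Curves of representations}\label{sec:curves}

Theorem~\ref{thm:energy} will let us discard some of the equations that define a representation of $\pi_1(W)$, leaving one fewer equation than there are unknowns. We solve the remaining equations with a variant of the algebraic Borsuk--Ulam theorem; compare~\cite{knebusch}.

\subsection{Odd equations}
Let $V$ be a complex affine variety with an algebraic involution $\iota$ and a commuting real structure $\sigma$. Call a regular function $f$ \emph{odd} if $f\circ\iota=-f$, and \emph{real} if $f\circ\sigma=\bar f$. A \emph{branch} of a curve at a point $P$ is a point over $P$ in its normalization.

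\begin{proposition}\label{prop:odd}
Let $P\in V$ be a smooth point, of local dimension $\beta\ge1$, that is fixed by $\iota$ and $\sigma$. Suppose that $\iota$ acts by $-1$ on the tangent space at $P$. Given real odd functions $f_1,\ldots,f_{\beta-1}$, there is an irreducible curve $C$ through $P$, invariant under $\iota$ and $\sigma$, on which every $f_j$ vanishes and which has an odd number of branches at $P$ fixed by both involutions.
\end{proposition}

\begin{proof}
The maximal ideal of the local ring at $P$ is generated by finitely many real odd functions. By a generic function we mean a generic linear combination of these.

Let $\Gamma$ be an $\iota$--invariant $1$--cycle and let $f$ be an odd function that does not vanish identically on any branch of $\Gamma$ at $P$. On two branches interchanged by $\iota$, the orders of $f$ are equal. On a fixed branch, $\iota$ acts nontrivially, since $P$ is an isolated fixed point; so $\iota$ negates a local parameter and $f$ has odd order. Thus the intersection number of $f$ with $\Gamma$ at $P$ is congruent modulo two to the number of $\iota$--fixed branches, counted with their coefficients in $\Gamma$. In particular, its parity is independent of $f$.

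Call an irreducible subvariety \emph{good} if it is invariant under both involutions and has odd multiplicity at $P$. The component of $V$ through $P$ is good. Suppose that $Z$ is good of dimension $j\ge2$ and that $f$ is real, odd, and not identically zero on $Z$. Let $\sum n_iZ_i$ be the divisor of $f$ on $Z$. Cutting $Z$ with $j-1$ generic functions gives an $\iota$--invariant $1$--cycle $\Gamma$ near $P$. Multiplicity is computed by generic sections, and intersections with divisors commute~\cite[Sections 2.4 and 4.3]{fulton}. Hence the intersection number of $\Gamma$ with $f$ at $P$ is $\sum n_i\mult_PZ_i$, and its intersection number with one more generic function is $\mult_PZ$. It follows that $\sum n_i\mult_PZ_i$ is odd. The two involutions permute the terms of this sum, with nontrivial orbits of even size, so some $Z_i$ is good.

Apply this to $f_1,\ldots,f_{\beta-1}$ in turn, skipping any function that already vanishes on the current subvariety. If necessary, continue with other real odd functions until a good curve $C$ is reached. Since $\mult_PC$ is odd, $C$ has an odd number of $\iota$--fixed branches at $P$. An odd number of these are fixed by $\sigma$.
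\end{proof}

\subsection{The extremal summand}
Let $K=\#\, m_{p,q}T(p,q)$ be a nontrivial linear combination of distinct torus knots, with $2\le p<q$. The fraction $\frac1p+\frac1q=\frac{p+q}{pq}$ is in lowest terms, so it determines $p$ and $q$. Thus, among the knots with $m_{p,q}\ne0$, exactly one minimizes $\frac1p+\frac1q$. We call it the \emph{extremal summand}.

\begin{theorem}\label{thm:reps}
Let $K$ have extremal summand $T(p,q)$, with coefficient $m$, and let $\omega=\frac1p+\frac1q$. Suppose that $J$ is topologically concordant to $K$. For all but finitely many $\alpha\in(\omega,1)$, there is a representation $\pi_1(S^3\setminus J)\to\SU(1,1)$ that sends the meridian to $D(\alpha)$ and the suitably oriented longitude to $D(mpq(\alpha-\omega))$.
\end{theorem}

\begin{proof}
List the summands with repetition as in Section~\ref{sec:double}, with $T_1=T(p,q)$. By Proposition~\ref{prop:active}, the summands that are active at $\omega$ are exactly the copies of $T(p,q)$. Let $a_i\in\pi_1(W)$ be the image of the generator $a$ of $\pi_1(E_i^+)$.

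\smallskip
\noindent\emph{The equations.} Choose a finite complex with one vertex that is homotopy equivalent to $W$. After elementary expansions, we can assume that $\mu$ and the $a_i$ are represented by distinct edges. Let $V_0$ be the variety of assignments of an element of $\SL_2(\C)$ to each edge, with $\mu$ assigned a diagonal matrix $\diag(t,t^{-1})$. The involutions $\iota$ and $\sigma$ act on $V_0$ and fix the point $\theta$. Write $x_i$ and $x_i'$ for the off-diagonal coordinates of $a_i$, and let $s=(x_1+x_1')/2$. We view the function $R$ for $T(p,q)$ as a rational function of $t=e^{i\pi\alpha}$. It has a simple zero at $t_0=e^{i\pi\omega}$.

Let $\mathcal C^2$ be the space of cellular $2$--cochains with coefficients in $\fg$. Taking the traceless part of each relator defines a map $\kappa\colon V_0\to\mathcal C^2\otimes\C$ that respects both involutions. Near $\theta$, its zeros are the representations. Choose a splitting
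$$\mathcal C^2=B\oplus I_+\oplus I_-\oplus B',$$
compatible with $\fg=\ft\oplus\fn$. Here $B$ is the space of coboundaries, and $I_\pm$ are spaces of $\fn$--valued cocycles that map isomorphically to complementary positive and negative definite subspaces of $I$. Denote the components of $\kappa$ in $B$ and $I_-$ by $\kappa_B$ and $\kappa_-$.

The derivative of $\kappa$ at $\theta$ is the coboundary map, restricted to the $1$--cochains whose value on $\mu$ is diagonal. These cochains form a complement to the $1$--coboundaries, because $e^{2\pi i\omega}\ne1$. So the derivative has image $B\otimes\C$, and its kernel is the complexification of $H^1(W;\ft)\oplus H^1(W;\fn)$. The first summand is one dimensional and is detected by $dt$, which vanishes on the second. After clearing the denominator of $R$, define $V\subset V_0$ by
$$\kappa_B=0,\qquad x_1x_1'=R(t).$$
Then $V$ is invariant under both involutions and is smooth of dimension $\beta_1$ at $\theta$, and $\iota$ acts by $-1$ on the tangent space there.

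On $V$, consider the following equations:
\begin{itemize}
\item $\kappa_-=0$;
\item $x_i=x_i'=s$, if $T_i$ is active;
\item $x_i=x_i'=0$, if $\omega$ is singular for $T_i$ but $T_i$ is not active.
\end{itemize}
In terms of $(x_i+x_i')/2$ and $(x_i-x_i')/2\sqrt{-1}$, these are given by real odd functions. By Proposition~\ref{prop:dim}, the first item consists of $\beta_1-2n$ equations. The others consist of $2n-1$ equations, since the index $i=1$ contributes only one. The total is $\beta_1-1$. Let $C\subset V$ be the curve provided by Proposition~\ref{prop:odd}.

\smallskip
\noindent\emph{The curve consists of representations.} Choose a $\sigma$--fixed branch of $C$ at $\theta$, with a real local parameter $u$. Along it, each edge is assigned a point of $\SU(2)$ over $\R[[u]]$, with $\mu$ assigned $D(\omega+\tau)$. The series $s$ is real and $s^2=R(\omega+\tau)$, so $\tau\le0$. Thus $s$ and $\tau$ determine a pivot for each $E_i^+$.

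Suppose that along the branch $\kappa=u^k\kappa_k+O(u^{k+1})$ with $\kappa_k\ne0$. Modulo $u^k$ we have a deformation $\rho$, and by Proposition~\ref{prop:rigid} it agrees with the pivots. By Theorem~\ref{thm:energy}, $\kappa_k$ lies in $B\oplus I_+\oplus I_-$ and represents a class of nonpositive square. Its components in $B$ and $I_-$ vanish by construction, and the form on $I_+$ is positive definite. This forces $\kappa_k=0$, a contradiction.

Hence the relators hold along the branch. Since $C$ is irreducible, they hold on all of $C$. We can now apply Theorem~\ref{thm:energy}(1) for every $k$. By~\eqref{eq:family}, along the branch both $\lambda_i^+$ and $\lambda_i^-$ map to $D(-pq\,\tau)$ if $T_i$ is active, and to the identity otherwise. The longitude of $K$ is the product of one longitude $h\mu^{-p_iq_i}$ for each summand $\pm T(p_i,q_i)$, with exponent the sign of that summand. So, suitably oriented, it maps to
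\begin{equation}\label{eq:longitude}
\diag\big((t/t_0)^{mpq},\,(t/t_0)^{-mpq}\big).
\end{equation}
Again this identity extends from the branch to all of $C$.

\smallskip
\noindent\emph{The function $t$ has odd degree.} Let $\overline C$ be the smooth projective model of $C$. The fixed set of $\sigma$ on $\overline C$ is a union of circles. All of its points lie over points of $C$, because the coordinates are bounded on $\SU(2)$. Let $S\subset\overline C$ be the set of points fixed by both $\sigma$ and $\iota$. Since $\iota$ has finitely many fixed points, it has either none or two on each of these circles. Thus $S$ has even order.

Each point of $S$ gives a diagonal representation, and such a representation is determined by $t$. So the points of $S$ with $t=t_0$ are the branches at $\theta$ fixed by both involutions, and there is an odd number of them. In particular, $t$ is not constant.

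The function $t$ descends to the quotient curve $\overline C/\iota$. We compute the parity of its degree there from the fiber over $t_0$. At a point of $\overline C$ with $t=t_0$, the equation $s^2=R(t)$ gives $\ord(t-t_0)=2\ord s$. If the point is not fixed by $\iota$, its image in $\overline C/\iota$ contributes this even number to the degree. If it is fixed, its image contributes $\ord s$, which is odd because $s$ is an odd function. The $\iota$--fixed points in the fiber that are not in $S$ are paired by $\sigma$. It follows that the degree is odd.

\smallskip
\noindent\emph{Real points.} Let $\alpha\in(\omega,1)$. Exclude the finitely many values for which $e^{i\pi\alpha}$ is a critical value of $t$, or is the value of $t$ at a point of $\overline C$ that does not lie over $C$. Since $t\circ\sigma=1/\bar t$, the fiber of $\overline C/\iota$ over $e^{i\pi\alpha}$ is invariant under $\sigma$. It has an odd number of points, so one of them is fixed. This gives a point of $C$ with $t=e^{i\pi\alpha}$ that is fixed by either $\sigma$ or $\iota\sigma$.

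By Proposition~\ref{prop:active}, $s^2=R(\alpha)<0$ at this point. Thus $s$ is not real, and the point is not fixed by $\sigma$. It is therefore a representation $\pi_1(W)\to\SU(1,1)$. The exterior of $J$ lies in $W$, and its peripheral torus is parallel to that of $K$. By~\eqref{eq:longitude}, the restriction to the exterior of $J$ is the desired representation.
\end{proof}

\section{Alternating knots}

Boyer, Gordon, and Watson~\cite{bgw} proved that the two-fold branched cover of an alternating knot has a fundamental group that is not left-orderable. This rules out irreducible $\SU(1,1)$ representations with $\alpha=\frac12$; compare~\cite{dunfield-rasmussen}. Since $\frac12$ might be one of the exceptional values in Theorem~\ref{thm:reps}, we need the same conclusion on an interval.

\begin{theorem}\label{thm:alt}
Suppose that $J$ has an alternating diagram with $n\ge1$ crossings. Let $\epsilon=|\cos\pi\alpha|$, and assume that $4n\epsilon<(1-\epsilon)^2$. Then every representation $\pi_1(S^3\setminus J)\to\SU(1,1)$ that sends a meridian to $D(\alpha)$ has abelian image.
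\end{theorem}

\begin{proof}
The Wirtinger generator of the $j$th arc acts on the hyperbolic plane as a rotation through $2\pi\alpha$ about a point $P_j$. Since the diagram is alternating, the $j$th arc passes over exactly one crossing. Let $j'$ and $j''$ be the arcs that end at this crossing. The rotation about $P_j$ carries one of $P_{j'}$ and $P_{j''}$ to the other, so they are at the same distance $d_j$ from $P_j$.

Let $Q_j$ be the midpoint of $P_{j'}$ and $P_{j''}$, and let $\delta_j=d(P_j,Q_j)$. Right triangle trigonometry gives $\tanh\delta_j=\epsilon\tanh d_j$. By the concavity of $\tanh$, we have $\delta_j\le\epsilon d_j$, and so $d(Q_j,P_{j'})\ge(1-\epsilon)d_j$. Set $r_j=d(P_1,P_j)$. The triangle inequality and the midpoint inequality for nonpositive curvature give
$$r_j^2-2\epsilon d_jr_j\le d(P_1,Q_j)^2\le\tfrac12\big(r_{j'}^2+r_{j''}^2\big)-(1-\epsilon)^2d_j^2.$$

Sum over $j$. Each arc has two ends, so the terms $r_j^2$ cancel. Traveling along the knot shows that $r_j\le2\sum_i d_i$ for every $j$. Thus
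$$(1-\epsilon)^2\sum d_j^2\le2\epsilon\sum d_jr_j\le4\epsilon\Big(\sum d_j\Big)^2\le4n\epsilon\sum d_j^2.$$
It follows that every $d_j$ is zero. The points $P_j$ then coincide, and the image lies in the stabilizer of a point, which is a circle.
\end{proof}

\section{Linear independence}

Mirror images and connected sums of alternating knots are alternating. So a knot lies in the subgroup generated by alternating knots if and only if it is concordant to one.

\begin{theorem}\label{thm:top}
The torus knots $T(p,q)$ with $3\le p<q$, other than $T(3,4)$ and $T(3,5)$, are linearly independent in the quotient of the topological concordance group by the subgroup generated by the alternating knots, $T(3,4)$, and $T(3,5)$.
\end{theorem}

\begin{proof}
The knots in question are those with $\frac1p+\frac1q<\frac12$. A nontrivial relation would give a linear combination $K$ of torus knots that is concordant to an alternating knot $J$ and whose extremal summand has $\omega=\frac1p+\frac1q<\frac12$. Choose an irrational $\alpha>\omega$ that is not exceptional in Theorem~\ref{thm:reps} and is close enough to $\frac12$ for Theorem~\ref{thm:alt} to apply. The resulting representation is abelian, so it is trivial on the longitude. But the longitude maps to $D(mpq(\alpha-\omega))$ with $m\ne0$, and this matrix has infinite order.
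\end{proof}

\begin{example}
The knots $T(3,6n+2)\cs-T(3,6n+1)$, $n\ge1$, left open in~\cite{aceto-alfieri} have extremal summand $T(3,6n+2)$. None of them is concordant to an alternating knot, even topologically. For $n=1$, every knot in the concordance class has $\SU(1,1)$ representations with meridian $D(\alpha)$ and longitude $D(24\alpha-11)$, for all but finitely many $\alpha\in(\frac{11}{24},1)$.
\end{example}

In the smooth category, the two remaining knots can be handled with Heegaard Floer theory. The second half of the next proof extends to all multiples an argument that Aceto and Alfieri~\cite{aceto-alfieri} gave for $T(3,5)\cs-T(3,4)$.

\begin{theorem}\label{thm:smooth}
The torus knots $T(p,q)$ with $3\le p<q$ are linearly independent in the quotient of the smooth concordance group by the subgroup generated by the alternating knots.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:top}, it is enough to consider a knot $K=mT(3,4)\cs m'T(3,5)$ that is smoothly concordant to an alternating knot $J$. The function $\U_J$ is linear on $[0,1]$ by~\cite[Theorem 1.14]{oss}. The slope of $\U_{T(3,4)}$ jumps by $3$ at $t=2/3$, and $\U_{T(3,5)}=\U_{T(3,4)}+\U_{T(2,3)}$; see~\cite{feller-krcatovich, kim-livingston}. Hence $m+m'=0$. Suppose that $m\ne0$. After taking mirror images, we can assume $m>0$.

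The two-fold branched covers of $T(3,4)$ and $T(3,5)$ are the boundaries of the negative definite $E_6$ and $E_8$ plumbings. For these plumbings, each correction term of the boundary is a maximum of numbers of the form $(c_1^2+b_2)/4$, by~\cite{os-plumbed}. So the correction terms of the first cover are at most $\frac32$, and that of the second is $2$. By additivity, every correction term of the two-fold branched cover $Y$ of $K$ is at most $-m/2$.

On the other hand, the two checkerboard surfaces of an alternating diagram have definite Goeritz forms of opposite signs. By~\cite{gordon-litherland}, the two-fold branched cover of $J$ thus bounds a smooth negative definite four-manifold. Attaching the branched cover of the concordance, which is a rational homology cobordism, shows that $Y$ bounds such a manifold $X$. Owens and Strle~\cite{owens-strle} proved that a definite integral lattice has a characteristic covector whose square is at most the rank in absolute value. So $X$ has a Spin$^c$ structure $\mathfrak s$ with $c_1(\mathfrak s)^2+b_2(X)\ge0$. By~\cite[Theorem 9.6]{os-absolute}, $4d(Y,\mathfrak s|_Y)\ge c_1(\mathfrak s)^2+b_2(X)\ge 0$, a contradiction. Thus $m=m'=0$.
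\end{proof}

\end{document}
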